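# The power of d choices can oscillate: a counterexample to asymptotic independence and insensitivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the supermarket model, each job joins the shortest of $d$ queues sampled from $N$. Bramson, Lu and Prabhakar postulated that stationary queues become independent as $N\to\infty$, for every job-size law and every local service discipline. For processor sharing, this would make the limiting queue-length law insensitive to the job-size law. We disprove both statements. For one phase-type law, every large fixed $d$, and an interval of subcritical loads, the unique mean-field fixed point is unstable and there is an attracting periodic orbit. The stationary system is exponentially unlikely to be near the fixed point. Its queues remain correlated, and the classical doubly exponential formula fails.

## 1. Introduction

The fixed point approximation replaces the stationary law of a large system by an equilibrium of its mean-field limit. Le Boudec [11] justified it for reversible systems. Without reversibility, the limit may oscillate [1, 4, 13]. A central open case is randomized load balancing with general job sizes.

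There are $N$ unit-speed processor-sharing servers with infinite buffers. Jobs arrive as a Poisson process of rate $\lambda N$. Their sizes are i.i.d. with law $G$ and mean $1/\mu$, and $\rho=\lambda/\mu<1$. Each job samples $d$ distinct servers uniformly and joins the one with fewest jobs, breaking ties uniformly. Let $X_i^N$ be the stationary number of jobs at server $i$. For exponential $G$, Vvedenskaya, Dobrushin and Karpelevich [15] (see also Mitzenmacher [12]) proved that

$$\lim_{N\to\infty}\mathbb P(X_1^N\ge k)=s_k^*:=\rho^{(d^k-1)/(d-1)}.\tag{1}$$

The *ansatz* of Bramson, Lu and Prabhakar [2] asserts that any finite number of stationary queues are asymptotically independent, for every $G$ and every local discipline. From it they deduced *asymptotic insensitivity*: under processor sharing, (1) would hold for every $G$.

The best previous results are the following.

- The ansatz holds for routing by workload, for FIFO with decreasing hazard rate, and for small arrival rates [3].
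- Under processor sharing, the mean-field limit holds on finite time intervals and its fixed point is insensitive [14].
- Asymptotic insensitivity has been proved for hyperexponential laws of order two [9].

The preprint [5] proves finite-time correlation bounds and also asserts stationary insensitivity in general. Our theorem contradicts that assertion. It is consistent with the finite-time bounds, which grow exponentially in time.

Let $P^N$ be the empirical law of the server states.

**Theorem 1.** *There is a law $G$, a mixture of an Erlang law and an exponential law, with the following property. For every sufficiently large $d$, there is a nonempty open interval of loads $\rho<1$ for which:*

*(a) The mean-field equation has a unique equilibrium $\pi$. It is linearly unstable, and there is a locally attracting periodic orbit.*

*(b) For some $r_0,c>0$ and all large $N$, the stationary system satisfies $\mathbb P(|P^N-\pi|_1<r_0)\le e^{-cN}$.*

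*(c) Asymptotic independence fails:*
$$\liminf_{N\to\infty}\ \sup_k\big|\operatorname{Cov}(1_{X_1^N\ge k},1_{X_2^N\ge k})\big|>0.$$

*(d) Asymptotic insensitivity fails:*
$$\liminf_{N\to\infty}\ \sup_k\big|\mathbb P(X_1^N\ge k)-s_k^*\big|>0.$$

Here $G$, $d$ and $\rho$ do not depend on $N$. In a frozen environment, each server is a product-form queue with a reversible queue-length process [8]. Thus the reversibility hypothesis of [11] cannot be weakened to this local form, even when the fixed point is unique.

Our $d$ is large and not explicit, and $1-\rho$ is of order $d^{-3}$. We do not settle the case $d=2$ or the FIFO discipline.

**The mechanism.** In our regime almost every server holds three jobs, and a vacancy is refilled almost at once. Nearly deterministic jobs then make a service slot behave like a clock of period 3. Arrivals not needed for refilling become fourth jobs, which delay the clocks they meet. This feedback amplifies the second harmonic of the clocks.

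Section 3 proves this instability for $d=\infty$. Section 4 obtains a supercritical Hopf bifurcation for finite $d$. Sections 5 and 6 treat the stationary system.

## 2. Setting

Take a large integer $K$ and $a\in[0.02,0.04]$, and put
$$\varepsilon=150/K,\qquad \eta=3a\varepsilon,\qquad M=\frac{(1-\eta)(1-\varepsilon)}{\eta\varepsilon}.$$
With probability $1-\eta$ a job is *short*: it consists of $K$ exponential stages of rate $K$. Otherwise it is *long*: it has one exponential stage of mean $M$. Then $\mu=\varepsilon/(1-\eta)$ and $M\asymp\varepsilon^{-2}$.

The phase of a job is either "long" or its number $j\le K$ of remaining stages. A server state $\sigma$ is a multiset of phases, and its *level* is the number of jobs. Let $n(\sigma)$ be the total number of remaining stages and $W(\sigma)$ the mean remaining work. At a busy server, service decreases $W$ at mean rate 1, and decreases $n$ by one at rate at least $1/M$.

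Measures are row vectors. We write $p_k$ for the restriction of $p$ to level $k$, $\langle p\rangle$ for its total mass, and
$$|p|_1=\sum_\sigma|p(\sigma)|,\qquad \|p\|=\sum_\sigma2^{n(\sigma)}|p(\sigma)|.$$
Let $\mathcal P$ be the set of probability vectors, with the $\ell^1$ metric. Stability always refers to $\|\cdot\|$.

The kernel $J$ adds a fresh job. Write the service generator as $B+D$, where $D$ contains the departure rates and $B$ the remaining entries, including the diagonal. The total departure rate is $H=D\mathbf 1\le K$.

Let $e_1$ give mass $1-\varepsilon$ to "long" and $\varepsilon/K$ to each other phase. Let $e_k$ be the law of $k$ independent such phases. Direct substitution gives
$$e_kD=\mu e_{k-1},\qquad e_kB=-\mu e_{k-1}J.\tag{2}$$

With $s_k=\sum_{j\ge k}\langle p_j\rangle$, the mean-field equation is
$$p'=p(B+D)+\sum_k\lambda_kp_k(J-I),\qquad \lambda_k=\lambda\sum_{i=0}^{d-1}s_k^is_{k+1}^{d-1-i}.\tag{3}$$
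Its vector field is Lipschitz on $\mathcal P$ and is a continuous polynomial for $\|\cdot\|$. Denote its semiflow by $\varphi_t$. Note that $\lambda_k\langle p_k\rangle=\lambda(s_k^d-s_{k+1}^d)$. By (2), $\pi_k=(s_k^*-s_{k+1}^*)e_k$ defines an equilibrium.

**Lemma 2.**

*(i) Let $\mathcal C\subset\mathcal P$ be compact and $t_1,\delta>0$. There are $\delta',c>0$ such that, for large $N$, if $p\in\mathcal C$ and $|P^N(0)-p|_1\le\delta'$, then*
$$\mathbb P\Big(\sup_{t\le t_1}|P^N(t)-\varphi_tp|_1>\delta\Big)\le e^{-cN}.$$

*(ii) Each finite system has a unique stationary law. The stationary laws of $P^N$ are tight, and their limit points are $\varphi$-invariant.*

*(iii) A $\varphi$-invariant law under which every $s_k$ is almost surely constant equals $\delta_\pi$. In particular, $\pi$ is the only equilibrium.*

*Proof.* (i) Choose a finite set $S$ carrying all but $\delta'$ of the mass of $\varphi_tp$, for all $p\in\mathcal C$ and $t\le t_1$. Then
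$$|P^N-\varphi_tp|_1\le2\sum_{\sigma\in S}|P^N(\sigma)-\varphi_tp(\sigma)|+2\delta'.$$
The drift of $P^N$ is (3) up to $O(1/N)$. Its coordinate martingales have jumps $O(1/N)$ at rate $O(N)$. The exponential martingale inequality and Gronwall's lemma finish the proof.

(ii) At level $k$ we have $k/K\le W\le Mk$. So the chosen server has $W$ at most $KM$ times that of the first server sampled. For $0<\theta\le1$, the drift of $\sum_iW_i^{1+\theta}$ is therefore at most
$$(1+\theta)\big(\rho(KM)^\theta-1\big)\sum_iW_i^\theta+CN.$$
The coefficient is negative for small $\theta$. Foster's criterion gives a unique stationary law, with $\sup_N\mathbb EW_1^\theta<\infty$. Tightness follows, and (i) gives invariance.

(iii) The rates $\lambda_k$ are constant and tend to 0. Hence (3) is the forward equation of an ergodic chain. By (2), its stationary law is proportional to $\big(\prod_{i<k}(\lambda_i/\mu)\,e_k\big)_k$, and by invariance $p$ equals this law almost surely. Summing $\mu\langle p_{j+1}\rangle=\lambda(s_j^d-s_{j+1}^d)$ over $j\ge k$ gives $s_{k+1}=\rho s_k^d$. Thus $p=\pi$. ∎

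Let the kernel $\Pi$ add fresh jobs to a state until it has at least three. On levels $\ge3$, let $L=(B+D)\Pi$. This is service with instant refilling. Arrivals below level 3 do not change $\hat p=p\Pi$, so
$$\hat p'=\hat pL+p_{\le2}\mathcal E+\sum_{k\ge3}\lambda_kp_k(J-I).\tag{4}$$
Here $\mathcal E=(B+D)\Pi-\Pi L$ maps levels $\le2$ to level 3 and does not depend on $d$.

For $k\ge4$, the restriction $L_{\ge k}$ to levels $\ge k$ satisfies $\|e^{tL_{\ge k}}\|\le e^{-t/(2M)}$. On level 3, $L$ is the finite irreducible generator $A=B+DJ$. Hence there are $C,\beta>0$, depending only on $K$, such that
$$\|ve^{tL}\|\le Ce^{-\beta t}\|v\|\qquad\text{whenever }\langle v\rangle=0.\tag{5}$$

## 3. Instability with instant refilling

Let $Y=(x,y)$ be a vector of mass one on levels 3 and 4. The *reduced system* $Y'=b(Y)$ is
$$x'=xA-rx+yD,\qquad y'=rxJ+yB,\qquad r=\frac{\mu-xH}{\langle x\rangle}.\tag{6}$$
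It conserves the workload $YW$. It has the line of equilibria $Y_\nu=((1-\nu)e_3,\nu e_4)$, on which $r=\mu\nu/(1-\nu)$. So $v_0=(-e_3,e_4)$ lies in the kernel of $Db(Y_\nu)$. Spectra are taken on vectors of mass zero.

**Proposition 3.** *Let $K$ be large. For small $\nu$, $Db(Y_\nu)$ has a simple eigenvalue $0$ and simple nonreal eigenvalues $z(a,\nu)$ and $\overline{z(a,\nu)}$. All other eigenvalues have negative real part. Moreover, for some $a_0\in(0.02,0.04)$,*
$$\operatorname{Re}z(a,0)>0\ \text{ for }a<a_0,\qquad \operatorname{Re}z(a_0,0)=0,\qquad \operatorname{Re}\partial_\nu z(a_0,0)<0.$$

*Proof.* Constants in this proof do not depend on $K$ or $a$, and limits are as $K\to\infty$. On level 3 put
$$Q_z=J(z-B)^{-1}D-I,\qquad R_z=(z-A)^{-1}.$$
Linearize (6) at $Y_\nu$ and eliminate $\delta y$ from the eigenvalue equation. This gives
$$\delta x\,(z-A-rQ_z)=(1-\nu)\,\delta r\,e_3Q_z,\qquad (1-\nu)\,\delta r=-\delta x\,(H+r\mathbf 1).$$
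Thus nonzero roots of
$$F(z,r)=1+e_3Q_z(z-A-rQ_z)^{-1}(H+r\mathbf 1)\tag{7}$$
are eigenvalues.

At $\nu=0$, $Db$ is $L$ plus the rank-one map $(\delta x,\delta y)\mapsto(\delta xH)(e_3,-e_3J)$. Hence $\det(z-Db)=\det(z-L)F(z,0)$. By (5), the eigenvalues in $\operatorname{Re}z\ge0$ are exactly the zeros of $F(\cdot,0)$, with multiplicity. By continuity it suffices to locate these zeros and compute one derivative.

Under $A$, the three slots are independent renewal processes run at speed $1/3$. Let $\Phi_z(\sigma)$ be the sum of $\mathbb Ee^{-3zS}$ over the jobs of $\sigma$, where $S$ is the job's remaining size. Then $R_zH=\Phi_z/\gamma$ and
$$F(z,0)=1+\frac{e_3Q_z\Phi_z}{\gamma},\qquad \gamma=1-(1-\eta)\Big(1+\frac{3z}K\Big)^{-K}-\frac{\eta}{1+3zM}.\tag{8}$$

To interpret $Q_z$, add a fresh job to $\sigma$ and serve until the first departure. If this takes time $\tau$ and leaves the state $\sigma'$, then
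$$Q_z\Psi(\sigma)=\mathbb E[e^{-z\tau}\Psi(\sigma')]-\Psi(\sigma).$$
Let $*$ be the state with three long jobs. We use three facts.

- By (2), $e_3Q_0=0$. That is, $\sigma\sim e_3$ implies $\sigma'\sim e_3$.
- If all four jobs are long, then $\sigma'=*$ and $\tau$ has transform $1/(1+zM)$.
- Otherwise, $\tau$ is at most four times the remaining size of a short job. Hence $\mathbb Ee^{2\tau}=O(1)$ and $\mathbb E[e^{2\tau};\text{ a long job leaves first}]=O(\varepsilon^2)$.

**Step 1: localization.** Let $\operatorname{Re}z\ge0$ and $|z|\ge\varepsilon$. Entrywise, $|e_3Q_z|\le2e_3$. Also $|\Phi_z|\le3$ and $|\Phi_z(*)|\le1/(M|z|)$. Therefore $e_3Q_z\Phi_z=O(\varepsilon)$.

A zero of $F$ must then satisfy $(1+3z/K)^{-K}=1+O(\varepsilon)$. Taking moduli gives $\operatorname{Re}z=O(\varepsilon)$ and $|z|=O(1)$, and hence $e^{-3z}=1+O(\varepsilon)$. So every zero in the closed right half-plane is within $O(\varepsilon)$ of some $i\omega$, with $\omega$ in a fixed finite subset of $\frac{2\pi}3\mathbb Z$.

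**Step 2: zeros near the origin.** Put $w=zM$. Suppose $|z|\le C\varepsilon$, and either $\operatorname{Re}z\ge0$ or $|w|\le1/6$. Since $1/M=O(\eta\varepsilon)$,
$$\gamma=\frac{3\eta w}{1+3w}\Big(1+\frac{3z}\eta+O(\varepsilon)\Big),\qquad e_3Q_z\mathbf 1=-\eta w\Big(\frac1{1+w}+O(\varepsilon)\Big).$$
Moreover $\Phi_z(*)=3/(1+3w)$ and $(\Phi_z-\Phi_z(*))/\gamma=O(1/\varepsilon)$. By the three facts, $e_3Q_z=e_3(Q_z-Q_0)$ has total variation $O(\varepsilon|z|)$ outside $*$. Consequently
$$F(z,0)=1-\frac1{(1+w)(1+3z/\eta)}+O(\varepsilon).$$
This does not vanish when $\operatorname{Re}z\ge0$ and $|w|\ge1/12$. On $|w|\le1/6$ it converges uniformly to $w/(1+w)$. By Rouché's theorem there is exactly one zero there, and it is simple. It is the known eigenvalue $0$.

**Step 3: the other zeros.** Fix $\omega\in\frac{2\pi}3\mathbb Z\setminus\{0\}$, and let $z=i\omega+\varepsilon\zeta$ with $\zeta$ bounded. Then
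$$\gamma=3\varepsilon\big(\zeta+a+\omega^2/100+o(1)\big).$$

Let $\sigma_j$ consist of two long jobs and a short job with $j$ stages left. Say that a family of functions $\Psi$ on level 3 has *profile* $f\in C[0,1]$ if
$$\sup|\Psi|=O(1),\qquad \Psi(*)=o(\varepsilon),\qquad \max_j|\Psi(\sigma_j)-f(j/K)|=o(1).$$
States with two or more short jobs have $e_3$-mass $O(\varepsilon^2)$. So such a family satisfies
$$e_3\Psi=3\varepsilon\Big(\int_0^1f+o(1)\Big).\tag{9}$$

Start from $\sigma_j$ with $t=j/K$. With probability tending to one, the added job is short, $\tau=4t+o(1)$, and the surviving short job has $(1-t+o(1))K$ stages left. This is the law of large numbers, and it is uniform in $j$. Together with the three facts, it shows that
$$Q_z\Psi\ \text{ has profile }\ e^{-4i\omega t}f(1-t)-f(t).\tag{10}$$

The function $\Phi_z$ has profile $f_0(t)=e^{-3i\omega t}$. So $Q_z\Phi_z$ has profile $f_1(t)=e^{-i\omega t}-e^{-3i\omega t}$. Put $\chi=\int_0^1f_1=(1-e^{-i\omega})/(i\omega)$. Locally uniformly on $\operatorname{Re}\zeta>-a$,
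$$F(i\omega+\varepsilon\zeta,0)\longrightarrow1+\frac{\chi}{\zeta+a+\omega^2/100}.\tag{11}$$
A zero of the limit has real part $-a-\omega^2/100-(\sin\omega)/\omega$. This is less than $-a$ if $|\omega|=2\pi/3$ or $|\omega|\ge2\pi$. For $\omega=\pm4\pi/3$ it equals $a_*-a$, where
$$a_*=\frac{3\sqrt3}{8\pi}-\frac{4\pi^2}{225}=0.031\ldots$$

By Hurwitz's theorem, there is one simple conjugate pair of zeros near $\pm4\pi i/3$, and no other nonzero root in the closed right half-plane. The pair has positive real part at $a=0.02$ and negative real part at $a=0.04$. Let $a_0$ be the first value at which its real part vanishes.

**Step 4: the derivative.** Take $\omega=4\pi/3$ and $z=z(a_0,0)$. We claim that if $\Psi$ has profile $f$, then
$$\gamma R_z\Psi\ \text{ has profile }\ 3\Big(\int_0^1f/f_0\Big)f_0.\tag{12}$$

Let $g=R_z\Psi$. Under $A$, the state $*$ is reached within time $1/\varepsilon$ with probability bounded below, from any state. Dynkin's formula gives $\sup|g|\le C/\varepsilon+|g(*)|$. The equation $(z-A)g=\Psi$ at $*$ gives $|g(*)|\le o(\varepsilon)+C\varepsilon^2\sup|g|$. Hence $\sup|g|=O(1/\varepsilon)$ and $g(*)=O(\varepsilon)$.

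Now run the $A$-chain $\sigma(s)$ from $\sigma_j$, and stop at the first departure time $\tau_1$. We get
$$g(\sigma_j)=\mathbb E\int_0^{\tau_1}e^{-zs}\Psi(\sigma(s))\,ds+(1-\eta)\Big(1+\frac{3z}K\Big)^{-j}g(\sigma_K)+O(\varepsilon).$$
For $j=K$ this yields
$$\gamma g(\sigma_K)\to\int_0^3e^{-i\omega s}f(1-s/3)\,ds=3\int_0^1f/f_0.$$
Multiplying the equation for general $j$ by $\gamma$ proves (12).

Put $m=\int_0^1f_1/f_0=\int_0^1e^{2i\omega t}dt-1$, so $\operatorname{Re}m<0$. At our zero, $3\varepsilon\chi/\gamma\to-1$. By (7), (9), (10) and (12),
$$\partial_rF=\frac{e_3Q_zR_zQ_z\Phi_z}{\gamma}+\frac{e_3Q_z\mathbf 1}z=\frac{9\varepsilon(m\chi+o(1))}{\gamma^2}=-\frac{3m+o(1)}\gamma.$$
Differentiating (11) gives $\partial_zF=(3+o(1))/\gamma$. Hence $dz/dr=m+o(1)$, which has negative real part. ∎

From now on $K$ is fixed. For $a$ slightly below $a_0$, the implicit function theorem gives $\nu_0(a)>0$ with $\operatorname{Re}z(a,\nu_0(a))=0$. Moreover $\nu_0(a)\to0$ as $a\uparrow a_0$.

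## 4. An attracting periodic orbit for finite d

Parametrize the load by $\rho=\nu^{1/d^3}$. Then $s_4^*\to\nu$ as $d\to\infty$.

We use the Hopf theorem for smooth equations $X'=V(X;\nu)$ in a Banach space ([7, Chapters 2–3]; the formula is in [10, Section 5.4]). Write $V_j$ for the $j$-th derivative in $X$ at the equilibrium. Suppose that two simple eigenvalues cross the imaginary axis transversally at $\pm i\omega\ne0$, and that the rest of the spectrum lies in $\operatorname{Re}z\le-\beta<0$. Let $q$ and $q^*$ be an eigenvector and a dual eigenvector for $i\omega$, with $q^*(q)=1$. Put
$$U_0=-V_1^{-1}V_2(q,\bar q),\qquad U_2=(2i\omega-V_1)^{-1}V_2(q,q),$$
$$\ell=\operatorname{Re}q^*\big[V_3(q,q,\bar q)+2V_2(q,U_0)+V_2(\bar q,U_2)\big].\tag{13}$$
If $\ell<0$, then for nearby parameters on the unstable side there is an asymptotically stable periodic orbit $\Gamma$. The unstable manifold of the equilibrium is a small disc bounded by $\Gamma$, and all its other points converge to $\Gamma$.

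**Proposition 4.** *Fix $a<a_0$ close enough to $a_0$. For all large $d$, equation (3) satisfies these hypotheses at $\pi$, with $\ell<0$, at a parameter $\nu_d\to\nu_0(a)$. The unstable side is $\nu<\nu_d$.*

*Proof.* **Step 1: coordinates.** Put $h=1/d$, $\xi_j=d^{3-j}p_j$ for $j\le2$, and $\Lambda(s)=\mu(1-e^{-s})/s$. At equilibrium, $\xi_j\to\log(1/\nu)e_j$. Near the limiting equilibrium, (3) and (4) read
$$\begin{aligned}
h\xi_2'&=\hat p_3D-\Lambda(\langle\xi_2\rangle)\xi_2+o(1),\\
h\xi_j'&=\xi_{j+1}D-\mu\xi_j+o(1)\qquad(j=0,1),\\
\hat p'&=\hat pL+\mu e^{-\langle\xi_2\rangle}\frac{\hat p_3}{\langle\hat p_3\rangle}(J-I)+o(1).
\end{aligned}$$
Indeed $s_3^d\to e^{-\langle\xi_2\rangle}$, while the rates $\lambda_k$ for $k\ge4$ are uniformly exponentially small in $d$. The errors tend to zero uniformly on a complex neighbourhood. So all their derivatives, including those in $\nu$, tend to zero as well.

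The limiting right sides of the $\xi$-equations vanish on a graph $\xi=\Xi(\hat p_3)$. On this graph $\mu e^{-\langle\xi_2\rangle}=\mu-\hat p_3H$, and
$$\Xi_0(x)=-\log\Big(1-\frac{xH}\mu\Big)\,\frac{xD^3}{\mu^2\,xH}.\tag{14}$$
The last fraction is smooth near $e_3$ and equals 1 on multiples of $e_3$.

Use the coordinates $X=(\tilde\xi,T,Y)$, where
$$\tilde\xi=\xi-\Xi(\hat p_3),\qquad T=p_{\ge5},\qquad Y=(\hat p_3+\langle T\rangle e_3,\ p_4).$$
The equation becomes $\mathcal M_hX'=V^h(X)$, where $\mathcal M_h$ multiplies $\tilde\xi$ by $h$ and fixes $T$ and $Y$. We have $V^h\to V^0$ with all derivatives, and $V^0(0,0,Y)=(0,0,b(Y))$. The equilibria converge to $(0,0,Y_\nu)$, smoothly in $\nu$.

**Step 2: the spectrum.** The $(\tilde\xi,T)$-block of $DV^0$ is block diagonal and stable. Its $\tilde\xi$-part has eigenvalues $-\mu$, $-\mu\nu$ and $-\Lambda(\log(1/\nu))$. Its $T$-part is $L_{\ge5}$.

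So for small $\beta$ and $h$, the corresponding block of $z\mathcal M_h-DV^h$ has a uniformly bounded inverse on $\operatorname{Re}z\ge-\beta$. Its Schur complement is the finite matrix $z-Db(Y_\nu)+o(1)$, uniformly in $z$. By Proposition 3 and Rouché's theorem, the spectrum in this half-plane consists of three simple eigenvalues. They converge to those of $Db(Y_\nu)$, with their $\nu$-derivatives and eigenvectors. In particular, the nonreal pair crosses the axis transversally at some $\nu_d\to\nu_0(a)$.

The third eigenvalue $z_h$ is real, and its eigenvector $v_h$ tends to $(0,0,v_0)$. Its sign follows from the exact balance for the workload $\mathcal W=pW$:
$$\mathcal W'=\rho-1+p_0=h^3(\xi_0-\xi_0^*),\tag{15}$$
where $\xi_0^*$ is the equilibrium value. Linearizing gives $z_h\,D\mathcal W(v_h)=h^3D\xi_0(v_h)$. Here $D\mathcal W(v_h)\to e_1W>0$, and $D\xi_0(v_h)\to-1/\nu$ by (14). Thus $z_h<0$.

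**Step 3: the limit of $\ell$.** The only singular term in (13) as $h\to0$ is $U_0$. Differentiate (15) once in the direction $U_0$ and twice in the directions $q,\bar q$, and add the results. The two terms containing $D^2\mathcal W$ cancel, because $q$ and $\bar q$ have opposite eigenvalues. We obtain
$$D\xi_0(U_0)+D^2\xi_0(q,\bar q)=0.\tag{16}$$

The operator $DV^0$ is Fredholm with kernel spanned by $(0,0,v_0)$, and $D\xi_0$ does not vanish on this kernel. So $U\mapsto(DV^0U,D\xi_0U)$ is bounded below. Together with (16) and $DV^hU_0=-D^2V^h(q,\bar q)$, this shows that $U_0$ converges.

The vector $U_2$ and the functional $q^*\mathcal M_h^{-1}$ converge by Step 2. The limits of $q$, $U_0$ and $U_2$ have only $Y$-components. Hence $\ell\to\ell_0$, where $\ell_0$ is expression (13) for the field $b$ at $Y_{\nu_0}$, with $U_0$ determined by
$$Db\,U_0=-D^2b(q,\bar q),\qquad D\Xi_0(U_0)+D^2\Xi_0(q,\bar q)=0.\tag{17}$$

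**Step 4: the sign.** Let $a\uparrow a_0$, so that $\nu_0\to0$. The field $b$ is smooth at $Y_0$, and the critical eigenvalues stay simple. Thus $q$, $q^*$ and $U_2$ stay bounded, and $U_0=tv_0+O(1)$ for a real number $t$.

Write $qH$ for $H$ applied to the level-3 part of $q$. It stays away from zero, since otherwise $L$ would have a nonzero imaginary eigenvalue. By (14), the second equation of (17) becomes
$$-\frac t{\nu_0}+\frac{|qH|^2}{\mu^2\nu_0^2}+O(1/\nu_0)=0.$$
So $t\to+\infty$. First-order perturbation theory gives $q^*D^2b(q,v_0)=\partial_\nu z$. By Proposition 3,
$$\ell_0=2t\operatorname{Re}\partial_\nu z+O(1)\longrightarrow-\infty.\qquad∎$$

## 5. The stationary system avoids the fixed point

Instability alone would not suffice, because trajectories might return to $\pi$. In the spirit of [6], we show that reaching $\Gamma$ from $\pi$ is exponentially more likely than leaving $\Gamma$.

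**Proposition 5.** *Take $a$ as in Proposition 4 with $\nu_0(a)<1/4$, take $d$ large, and take $\nu<\nu_d$ close enough to $\nu_d$. Then Theorem 1(b) holds.*

*Proof.* Distances in this proof are in $\ell^1$.

**Step 1: a direction of escape.** The vectors $\delta_{\sigma'}-\delta_\sigma$, over possible transitions $\sigma\to\sigma'$ of one server, span a $\|\cdot\|$-dense subspace of the vectors of mass zero. Fix one that is not in the stable subspace at $\pi$.

For small $\theta>0$, the probability vector $p^\theta=\pi+\theta(\delta_{\sigma'}-\delta_\sigma)$ lies off the local stable manifold. Its orbit therefore leaves a neighbourhood of $\pi$ close to the unstable manifold. Since the basin of $\Gamma$ is open, this orbit converges to $\Gamma$. It stays in $\{s_4<1/3\}$.

**Step 2: tails.** While $s_4\le1/2$, a server with at least four jobs receives arrivals at rate at most $\lambda d2^{1-d}$. Until $s_4$ first exceeds $1/2$, we can therefore dominate the stage counts $n(\sigma_i)$ by independent chains $\bar n_i$ on $\{4K,4K+1,\dots\}$. These chains jump up by $K$ at rate $\lambda d2^{1-d}$, and down by 1 at rate $1/M$ when possible. For large $d$, their drift gives $\mathbb E4^{\bar n_i(t)}\le4^{\bar n_i(0)}+C$.

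Suppose $|P^N(0)-\pi|_1\le\delta$. Then the average over $i$ of $\mathbb P(\bar n_i(t)\ge j)$ is at most $C_04^{-j}+\delta$, with $C_0\ge1$ independent of $t$ and $\delta$. Let
$$\mathcal K=\{p\in\mathcal P:\ p(n\ge j)\le C_04^{-j}\text{ for all }j\}.$$
This set is $\|\cdot\|$-compact.

Apply Hoeffding's inequality for each $j$ up to the first one with $C_04^{-j}\le\delta$. Except with probability $C_\delta e^{-2\delta^2N}$, every empirical tail of the $\bar n_i(t)$ is at most $C_04^{-j}+3\delta$. Moving the top $3\delta$ of mass to the empty state shows that, for every $t$,
$$\mathbb P\Big(\operatorname{dist}(P^N(t),\mathcal K)>6\delta,\ \sup_{[0,t]}s_4\le\tfrac12\Big)\le C_\delta e^{-2\delta^2N}.\tag{18}$$

**Step 3: staying near $\Gamma$.** Choose $r_1>0$ such that $\Gamma\subset O=\{s_4<1/3,\ |p-\pi|_1>2r_1\}$. Let
$$\mathcal C=\{p\in\mathcal K:\operatorname{dist}(p,\Gamma)\le2\delta_1\}.$$
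The two norms induce the same topology on $\mathcal K\cup\Gamma$. So for small $\delta_1<\min(r_1,1/6)$, orbits from $\mathcal C$ stay in $O$, and they are all within $\delta_1/2$ of $\Gamma$ at some time $t_1\ge1$.

By Lemma 2(i), there is $\delta_2\le\delta_1$ with the following property. Suppose $P^N(t)$ is within $\delta_1$ of $\Gamma$ and within $\delta_2$ of $\mathcal K$. Then, except with exponentially small probability:

- $s_4<1/2$ and $|P^N-\pi|_1>r_1$ throughout $[t,t+t_1]$;
- $P^N(t+t_1)$ is within $\delta_1$ of $\Gamma$.

Take $\delta=\delta_2/6$ in (18). Choose $c_1>0$ so that the two failure probabilities sum to at most $e^{-2c_1N}$ for large $N$. The constant $c_1$ does not depend on $\theta$.

**Step 4: comparison.** Near $\pi$, each jump of the system is of type $\sigma\to\sigma'$ with probability bounded below. So the next $\lfloor\theta N\rfloor$ jumps are all of this type, and occur before time 1, with probability at least $e^{-C\theta N}$. Here $C$ does not depend on small $\theta$.

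Fix a small $\theta<\delta/4$ with $C\theta<c_1/2$. Let $U=\{|p-\pi|_1<r_0\}$ with $r_0<r_1$ sufficiently small. From any state in $U$, these jumps bring $P^N$ within $r_0+2/N$ of $p^\theta$, and within $\delta$ of $\pi$. By Step 1 and Lemma 2(i), $P^N$ then comes within $\delta_1$ of $\Gamma$ in bounded time, keeping $s_4<1/2$, with probability tending to one. By Step 3 and (18), it then remains outside $U$ for $\lceil e^{c_1N}\rceil$ periods of length $t_1$, again with probability tending to one.

Thus there is a fixed $t_0$ such that, from any state in $U$, the process avoids $U$ throughout $[t_0,e^{c_1N}]$ with probability at least $\frac12e^{-c_1N/2}$. In stationarity, consider the event of starting in $U$ and then avoiding it in this way. Its time shifts by $jt_0$, for $0\le j\le e^{c_1N}/t_0$, are disjoint. Hence $\mathbb P(P^N\in U)\le2t_0e^{-c_1N/2}$. ∎

## 6. Oscillations cannot average to the classical formula

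**Proposition 6.** *There is $\nu_1>0$, depending only on $K$, such that the following holds for $\nu$ in any compact subset of $(0,\nu_1)$ and all large $d$. A $\varphi$-invariant law with $\mathbb Es_k=s_k^*$ for all $k$ equals $\delta_\pi$.*

The idea is that fluctuations increase the mean flow into level 4, by convexity. For small $\nu$, no other effect can compensate.

*Proof.* Let $p(t)$, $t\in\mathbb R$, be the corresponding stationary solution. Write $\delta f=f(p)-f(\pi)$, and put
$$u=p-\pi,\qquad \bar u=\mathbb Eu,\qquad Z=\delta(s_3^d),\qquad \Delta=\mathbb EZ.$$
By hypothesis, $\langle\bar u_k\rangle=0$ for every $k$. Constants $C$ depend only on $K$, and constants $C'$ may also depend on the compact set of values of $\nu$. The symbol $o(1)$ refers to $d\to\infty$.

**Step 1: almost sure bounds.** Equation (3) gives
$$s_{k+1}'\ge\lambda s_k^d-(K+1)s_{k+1}.\tag{19}$$
In particular, no $s_k$ decays faster than at rate $K+1$. Integrating over a time $1/d$ gives $\vartheta s_{k+1}(t+1/d)\ge(\vartheta s_k(t))^d$, where $\vartheta^{d-1}=\lambda e^{-2(K+1)}/d$. Iterating,
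$$\mathbb E(\vartheta s_k)^{d^j}\le\mathbb Es_{k+j}=s^*_{k+j}\le(s_k^*)^{d^j}.$$
Let $j\to\infty$. Since $\vartheta\to1$, we get $s_k\le2s_k^*$ almost surely, for all $k$. Hence $\|u\|\le C$ and $s_4\le2\nu$. By (19), also $\int_t^{t+1}|Z|\le C\nu$.

On the convex set $\{s_k\le2s_k^*\text{ for all }k\}$, the maps $s_4^d$ and $\sum_{k\ge4}\lambda_kp_k(J-I)$ have first and second derivatives $o(1)$. We call them *negligible terms*. Their deviations are $o(1)\|u\|$, and their mean deviations are $o(1)(\|\bar u\|+\mathbb E\|u\|^2)$.

**Step 2: the convexity gap.** Let $\psi(x)=x^2/(1+|x|)$. This function is convex, and $\psi(cx)\le c^2\psi(x)$ for $c\ge1$. If $1+\hat y=(1+y/d)^d$ with $y\ge-d$, then
$$\psi(y)+\psi(\hat y)\le C(\hat y-y).$$
Indeed, Bernoulli's inequality gives $\hat y-y\ge(\sqrt{1+\hat y}-1)^2$, and $\hat y-y\ge y^2/4$ for $y\ge-2$. For $y<-2$ we have $\hat y-y\ge|y|/2$.

Take $y=d\,\delta s_3/s_3^*$, which has mean zero. Since $(s_3^*)^d\to\nu$, we obtain $\Delta\ge0$ and
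$$\mathbb E\psi(d\,\delta s_3)\le C'\Delta,\qquad \mathbb E\frac{Z^2}{\nu+|Z|}\le C\Delta.$$
Put $\tilde Z(t)=\int_0^\infty e^{-\beta s}|Z(t-s)|\,ds$, with $\beta$ from (5). The second bound, Cauchy–Schwarz and Step 1 give
$$\mathbb EZ^2\le C\Delta,\qquad \mathbb E\tilde Z^2\le C\nu\Delta.\tag{20}$$

**Step 3: levels below 3.** Let $\Theta=\|u_{\le2}\|$. For $j\le2$,
$$|\delta\lambda_j|\le d^2(|\delta s_j|+|\delta s_{j+1}|),\qquad \|\pi_j\|\le C'd^{j-3}.$$
If $1-s_3\le2(1-s_3^*)$, then $\lambda_j\ge d/C'$. Otherwise $\|u_j\|\le C|\delta s_3|$. In both cases (3) yields
$$\frac{\mathrm d}{\mathrm dt}\|u_j\|\le-\frac d{C'}\|u_j\|+C'\Big(d|\delta s_3|+d\sum_{i<j}\|u_i\|+\|u\|\Big).$$
So $d\|u_j\|$ is at most $C'$ times an exponential average of past values of the bracket. Apply Jensen's inequality successively for $j=0,1,2$. This gives
$$\mathbb E\psi(d\Theta)\le C'(\Delta+\mathbb E\|u\|^2).\tag{21}$$
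Since $\Theta\le C$, we also have $\Theta^2\le C\psi(d\Theta)/d$.

**Step 4: the variance.** Put $\alpha_k=\lambda_k\langle p_k\rangle$ and $u_k^\perp=p_k-\langle p_k\rangle e_k$. Then
$$\delta(\lambda_kp_k)=\delta\alpha_k\,e_k+\lambda_ku_k^\perp.\tag{22}$$
We have $\delta\alpha_3=\lambda Z$ up to a negligible term, and $\|u_3^\perp\|\le C\langle p_3\rangle\|u\|$. Hence $\|\delta(\lambda_3p_3)\|\le C|Z|+C\nu\|u\|$.

Write $\|\cdot\|_2$ for the root mean square. Variation of constants in (4), with (5), gives
$$\|u\|_2\le C\|\tilde Z\|_2+C\nu\|u\|_2+C\|\Theta\|_2.$$
For small $\nu$ and large $d$, (20) and (21) now imply
$$\mathbb E\|u\|^2\le C\nu\Delta,\qquad \mathbb E\psi(d\Theta)\le C'\Delta.\tag{23}$$

**Step 5: the mean.** Put $\lambda_k^*=\lambda_k(\pi)$ and $\kappa_k=\mathbb E[\delta\lambda_k\,u_k^\perp]$. Since $\mathbb Eu_k^\perp=\bar u_k$, averaging (22) gives
$$\mathbb E\delta(\lambda_kp_k)=(\mathbb E\delta\alpha_k)e_k+\lambda_k^*\bar u_k+\kappa_k.\tag{24}$$

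For $j\le2$ we have $|\delta\lambda_j|\le Cd\min(1,d\Theta)$. So $\|\kappa_j\|\le C'\Delta$ by (23). Averaging (3) successively at levels $0,1,2$ shows that the left side of (24) is $O(\|\bar u\|)$ at these levels. The same then holds for its mass $\mathbb E\delta\alpha_j$. Since $\lambda_j^*\ge d/C'$,
$$\|\bar u_{\le2}\|=o(1)(\|\bar u\|+\Delta).$$

At level 3, $\lambda_3^*\le C\nu$ and $\delta\lambda_3\langle p_3\rangle=\delta\alpha_3-\lambda_3^*\langle u_3\rangle$. By (20) and (23),
$$\|\kappa_3\|\le C\,\mathbb E\big[(|Z|+\|u\|)\|u\|\big]\le C\sqrt\nu\,\Delta.$$
Averaging (4) and using (5) gives $\|\bar u\|\le C\Delta+C\nu\|\bar u\|$. So $\|\bar u\|\le C\Delta$, and (24) becomes
$$\mathbb E\delta(\lambda_3p_3)=\lambda\Delta\,e_3+O(\sqrt\nu\,\Delta).$$

Finally, average (4) on levels $\ge4$ only. By (2), $e_3J(-L_{\ge4})^{-1}=e_4/\mu$. Therefore
$$\bar u_{\ge4}=\rho\Delta\,e_4+O(\sqrt\nu\,\Delta),$$
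with a constant depending only on $K$. The left side has mass zero. For small $\nu$ this forces $\Delta=0$, and then $u=0$ by (23). ∎

## 7. Proof of Theorem 1

Fix $K$ as in Proposition 3. Fix $a<a_0$ as in Proposition 4, with $\nu_0(a)<\min(\nu_1,1/4)$. This determines $G$. For each large $d$, let $\rho=\nu^{1/d^3}$, with $\nu$ in a sufficiently short open interval whose right endpoint is $\nu_d$.

Part (a) follows from Lemma 2(iii) and Proposition 4. Part (b) is Proposition 5.

By Lemma 2(ii), every sequence of values of $N$ has a subsequence along which the stationary law of $P^N$ converges to a $\varphi$-invariant law. By (b), this law is not $\delta_\pi$. Exchangeability gives, for each $k$,
$$\mathbb P(X_1^N\ge k)\to\mathbb Es_k,\qquad \operatorname{Cov}(1_{X_1^N\ge k},1_{X_2^N\ge k})\to\operatorname{Var}s_k.$$
By Lemma 2(iii), some $\operatorname{Var}s_k$ is positive. By Proposition 6, some $\mathbb Es_k$ differs from $s_k^*$. Since the sequence was arbitrary, (c) and (d) follow. ∎

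## References

1. M. Benaïm and J.-Y. Le Boudec, A class of mean field interaction models for computer and communication systems, *Performance Evaluation* 65 (2008).
2. M. Bramson, Y. Lu and B. Prabhakar, Randomized load balancing with general service time distributions, *Proc. ACM SIGMETRICS* (2010), 275–286.
3. M. Bramson, Y. Lu and B. Prabhakar, Asymptotic independence of queues under randomized load balancing, *Queueing Systems* 71 (2012), 247–292.
4. J. Cho, J.-Y. Le Boudec and Y. Jiang, On the asymptotic validity of the decoupling assumption for analyzing 802.11 MAC protocol, arXiv:1106.6328.
5. M. C. Fittipaldi, M. Jonckheere and S. I. López, Convergence properties of many parallel servers under power-of-D load balancing, arXiv:1809.05373.
6. M. Freidlin and A. Wentzell, *Random Perturbations of Dynamical Systems*, Springer, 1984.
7. M. Haragus and G. Iooss, *Local Bifurcations, Center Manifolds, and Normal Forms in Infinite-Dimensional Dynamical Systems*, Springer, 2011.
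8. F. P. Kelly, *Reversibility and Stochastic Networks*, Wiley, 1979.
9. G. Kielanski and B. Van Houdt, On the asymptotic insensitivity of the supermarket model in processor sharing systems, *Proc. ACM Meas. Anal. Comput. Syst.* 5 (2021).
10. Yu. A. Kuznetsov, *Elements of Applied Bifurcation Theory*, 3rd ed., Springer, 2004.
11. J.-Y. Le Boudec, The stationary behaviour of fluid limits of reversible processes is concentrated on stationary points, *Networks and Heterogeneous Media* 8 (2013), 529–540.
12. M. Mitzenmacher, The power of two choices in randomized load balancing, *IEEE Trans. Parallel Distrib. Syst.* 12 (2001).
13. A. Rybko, S. Shlosman and A. Vladimirov, Spontaneous resonances and the coherent states of the queuing networks, *J. Stat. Phys.* 134 (2009).
14. T. Vasantam, A. Mukhopadhyay and R. R. Mazumdar, The mean-field behavior of processor sharing systems with general job lengths under the SQ(d) policy, *Performance Evaluation* 127 (2018), 120–153.
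15. N. D. Vvedenskaya, R. L. Dobrushin and F. I. Karpelevich, Queueing system with selection of the shortest of two queues: an asymptotic approach, *Probl. Inf. Transm.* 32 (1996).
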